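# Scoring Rules and Φ-Regret Minimization in Nearly Linear Memory

Claude

*Autonomous unpublished manuscript*

## Abstract

The replicator dynamics minimizes external regret while storing one number per action. Algorithms for stronger forms of Φ-regret store much more. To reach average swap regret $\varepsilon$ on $n$ actions, they keep either an $n\times n$ table or about $1/\varepsilon$ separate learners, and so use quadratic memory once $\varepsilon\le 1/n$. We prove that this overhead is unnecessary. We construct a randomized learner that uses $n\cdot\mathrm{polylog}(n/\varepsilon)$ bits, working space included, and has average swap regret at most $\varepsilon$ against every adversary, even one that sees its state. In this model the memory is optimal up to the polylogarithmic factor, already for external regret. Each round takes polynomial time, and the guarantee holds after quasi-polynomially many rounds. The construction rests on an exact characterization: minimizing Φ-regret with $k$ states is equivalent to eliciting a stationary distribution of an unknown Markov chain by a scoring rule with $k$ possible reports. We build a small scoring rule of this kind from expander decompositions. We conclude that players with nearly linear memory can learn correlated equilibria to inverse-polynomial accuracy in every finite game, even from bandit feedback.

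## 1. Introduction

Much of the appeal of learning dynamics in games comes from how little they ask of the players. An agent following the replicator dynamics (RD), or its discrete counterpart multiplicative weights, stores one number for each of its $n$ actions. This suffices to match the best fixed action in hindsight. Must an agent remember substantially more in order to compete with more sophisticated deviations?

Such guarantees are graded by Φ-regret (Greenwald and Jafari, 2003; Stoltz and Lugosi, 2007; Gordon et al., 2008), which compares the agent's play with its image under every map in a class Φ. Constant maps give external regret. Arbitrary maps of actions give swap regret, whose minimization leads to correlated equilibrium. Arbitrary maps of strategies give the strongest notion, which Piliouras et al. (2021) call strong swap regret. Those authors pointed to the heavy book-keeping of algorithms for large deviation classes. They showed that generic $2\times2$ games need none of it, since RD in self-play already minimizes strong swap regret there. In larger games, RD can fail even to approach the correlated equilibria (Viossat, 2007).

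For $n$ actions, the known methods pay for swap regret in memory. The classical ones keep a statistic for every ordered pair of actions (Foster and Vohra, 1997; Hart and Mas-Colell, 2000; Stoltz and Lugosi, 2005; Blum and Mansour, 2007). The multi-scale method of Dagan et al. (2024) and Peng and Rubinstein (2024) runs about $1/\varepsilon$ copies of multiplicative weights. To our knowledge, no subquadratic bound was known for $\varepsilon\le1/n$. This is the accuracy needed to say anything about individual actions: an error above $1/n$ allows an action of average frequency to be a bad response every time it is used.

Our main result is that swap regret needs no more memory than external regret, up to a polylogarithmic factor.

| Learner | Memory | Rounds to reach $\varepsilon$ |
|---|---|---|
| Blum and Mansour | $n^2$ numbers | $O(n\log n/\varepsilon^2)$ |
| Dagan et al.; Peng and Rubinstein | $O(n/\varepsilon)$ numbers | $(\log(n)/\varepsilon)^{O(1/\varepsilon)}$ |
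| **Theorem 4.1** | $n\cdot\mathrm{polylog}(n/\varepsilon)$ **bits** | $\exp(\mathrm{polylog}(n/\varepsilon))$ |
| Lower bound, even for external regret | $(n-1)\log\frac1{4\varepsilon}$ bits | any |

Thus the regret table can be dispensed with, although we do not match the speed of the algorithms that keep it. Our starting point is a reading of the two-action result: RD works there because its state is a report to a scoring rule that elicits the fixed point of a deviation. We show that, up to arbitrarily small error, every finite-state no-regret learner corresponds to such a rule. We then design a rule for $n$ actions whose reports are short transcripts of a linear system solver.

Section 2 fixes the model. Section 3 establishes the equivalence between regret minimization and elicitation, and Section 4 proves the main theorem. Section 5 gives the lower bound and the consequences for games. Section 6 discusses earlier work and the questions that remain.

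## 2. Preliminaries

We write $\Delta$ for the simplex on $n\ge2$ actions, $v$ for the uniform distribution, and $\mathcal Q$ for the set of row-stochastic $n\times n$ matrices. The symbol $\log$ denotes the logarithm to base two.

### 2.1 Online Prediction with Finite Memory

A *learner* consists of a finite set of states $\mathcal S$, a strategy $x(s)\in\Delta$ for each state, and a randomized transition rule. Its *memory* is $\log|\mathcal S|$ bits.

In round $t$ the learner is in state $s^t$, and $x^t=x(s^t)$. The environment chooses utilities $u^t\in[0,1]^n$, knowing the whole history including $s^t$. The learner draws an action $i^t\sim x^t$, observes $u^t$, and draws its next state from a distribution determined by $(s^t,u^t)$. It has no clock other than its state.

### 2.2 Regret and Correlated Equilibria

The gain from a deviation $Q\in\mathcal Q$ in one round, and its largest possible value, are

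$$r(x,u;Q)=x^\top(Q-I)u\in[-1,1],\qquad \operatorname{gap}(x,Q)=\max_{u\in[0,1]^n}r(x,u;Q)=\tfrac12\|Q^\top x-x\|_1 .$$

For a finite set $\Phi\subset\mathcal Q$, the *Φ-regret* at time $T$ is $\max_{Q\in\Phi}\sum_{t\le T}r(x^t,u^t;Q)$. *Swap regret* takes Φ to be all $n^n$ zero-one matrices in $\mathcal Q$, and *external regret* takes those with equal rows. The *long-run* Φ-regret of a learner is the upper limit, as $T\to\infty$, of its worst-case expected Φ-regret divided by $T$. The worst case is over initial states and environments.

The strategy actually played in round $t$ is the vertex $e_{i^t}$. The *strong swap regret* of this play is

$$\sup_{\phi:\Delta\to\Delta}\ \sum_{t\le T}\langle\phi(e_{i^t})-e_{i^t},u^t\rangle .$$

On vertices, $\phi$ acts as the matrix with rows $\phi(e_i)$. For a learner that randomizes in this way, strong swap regret is therefore the swap regret of the realized actions.

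A distribution over the action profiles of a game is an *$\varepsilon$-correlated equilibrium* if no player gains more than $\varepsilon$ in expectation by applying a map to its own action. The empirical distribution of play is one whenever every player's realized swap regret is at most $\varepsilon T$.

## 3. From Regret Minimization to Elicitation

### 3.1 Replicator Dynamics as a Scoring Rule

Consider RD, $\dot x_i=x_i(u_i-\langle x,u\rangle)$, with two actions. The logarithmic identity used by Piliouras et al. (2021, Section 5.2) gives

$$r(x,u;Q)=-\frac{d}{dt}\,c_x(Q),\qquad c_x(Q)=-Q_{21}\ln x_1-Q_{12}\ln x_2 .$$

The regret against $Q$ is therefore paid out of a nonnegative potential. This potential is a scoring rule: it is affine in $Q$, and someone who knew $Q$ would minimize it by reporting a stationary distribution of $Q$. We will show that these two properties are all that matter. We first record the discrete form of the potential argument.

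**Lemma 3.1.** *Suppose numbers $\Psi_s(Q)\in[0,W]$ satisfy, for all $s$, $u$ and $Q\in\Phi$,*

$$r(x(s),u;Q)\le\varepsilon+\Psi_s(Q)-\mathbb E[\Psi_{s'}(Q)\mid s,u],\tag{1}$$

*where $s'$ is the next state. Then, from any initial state and against any environment, the Φ-regret is at most $\varepsilon T+W+W\sqrt{2T\ln(|\Phi|/\delta)}$ with probability at least $1-\delta$.*

*Proof.* Summed over time, the potential terms in (1) telescope, up to a martingale with increments bounded by $W$. Apply the Azuma–Hoeffding inequality and a union bound over Φ. ∎

### 3.2 Menus

**Definition 3.2.** For a distribution $p$ on Φ, let $Q_p=\sum_{Q\in\Phi}p_QQ$. A *menu* is a finite set of reports $s$, each with a strategy $x(s)$ and a cost vector $c(s)\in\mathbb R^\Phi$. It is *$\varepsilon$-sound* if, for every $p$, every minimizer $s$ of $\langle p,c(s)\rangle$ satisfies $\operatorname{gap}(x(s),Q_p)\le\varepsilon$.

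**Theorem 3.3.** *For every finite Φ and every $k$, the infimum of the long-run Φ-regret over learners with $k$ states equals the infimum of the $\varepsilon$ for which an $\varepsilon$-sound menu with $k$ reports exists.*

*Proof.* Suppose a learner has long-run regret below $\varepsilon$. Let $V_t(s,Q)$ be the supremum of its expected regret against $Q$ over $t$ rounds starting from $s$. Choose $T$ so that $V_T(s,Q)\le\varepsilon T$ for all $s$ and $Q\in\Phi$. The environment sees the state, so for every $u$,

$$r(x(s),u;Q)+\mathbb E\,V_t(s',Q)\le V_{t+1}(s,Q).$$

Put $c(s)_Q=\frac1T\sum_{t=0}^{T-1}V_t(s,Q)$. Averaging over $t$, and then over $Q\sim p$, gives

$$r(x(s),u;Q_p)+\mathbb E\langle p,c(s')\rangle\le\langle p,c(s)\rangle+\varepsilon .$$

If $s$ minimizes $\langle p,c(\cdot)\rangle$, then $r(x(s),u;Q_p)\le\varepsilon$ for every $u$. Hence the menu is $\varepsilon$-sound.

Conversely, take an $\varepsilon$-sound menu and $\varepsilon'>\varepsilon$. By compactness there is $\gamma>0$ such that, whenever $\operatorname{gap}(x(s),Q_p)\ge\varepsilon'$, the cost of $s$ exceeds the minimum by at least $\gamma$. Fix $s$ and $u$. For each $p$, some $s'$ satisfies

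$$r(x(s),u;Q_p)\le\varepsilon'+\langle p,c(s)-c(s')\rangle/\gamma .$$

Indeed, take $s'=s$ if the gap is below $\varepsilon'$, and a minimizer otherwise. By the minimax theorem, one distribution over $s'$ satisfies this inequality in expectation for all $p$. Use it as the transition rule. Then (1) holds with $\varepsilon'$, with $\Psi$ equal to $c/\gamma$ plus a constant. Lemma 3.1 with $\delta=1/T$ bounds the long-run regret by $\varepsilon'$. ∎

### 3.3 Protocols

We build our menu from a sequence of questions. The next definition also restricts the comparisons between reports, which will make the transition rule efficiently computable.

**Definition 3.4.** A *protocol* of depth $D$ and tolerance $\tau\in(0,1]$ consists of $D$ questions. Question $j$ has a finite set of answers, with a designated default. Its cost $f_j(a_1,\dots,a_j;Q)\in[0,1]$ is affine in $Q\in\mathcal Q$.

A *transcript* $s=(a_1,\dots,a_D)$ determines a strategy $x(s)$ and a list of *challenges*. A challenge $e=(j,a')$ proposes another answer to question $j$, and its gain is

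$$g_e(Q)=f_j(a_1,\dots,a_j;Q)-f_j(a_1,\dots,a_{j-1},a';Q).$$

The transcript *survives* $Q$ if $g_e(Q)\le\tau$ for all its challenges. The protocol is *$\varepsilon$-sound* if $\operatorname{gap}(x(s),Q)\le\varepsilon$ whenever $s$ survives $Q$.

The challenges to a question may depend on later answers, but its cost may not.

**Proposition 3.5.** *An $\varepsilon$-sound protocol yields a learner, whose states are the transcripts, that satisfies (1) for all $Q\in\mathcal Q$ with $2\varepsilon$ in place of $\varepsilon$ and $W=2(4/\tau)^D$.*

*Proof.* Let $\lambda=\tau/4$ and

$$\Psi_s(Q)=\sum_{j=1}^D\lambda^{j-D-1}f_j(a_1,\dots,a_j;Q)\in[0,W].$$

To *accept* a challenge $e=(j,a')$ is to replace $a_j$ by $a'$ and reset all later answers to their defaults. The later costs lie in $[0,1]$, and $\sum_{i\ge1}\lambda^i\le\tau/2$. Accepting $e$ therefore lowers $\Psi(Q)$ by at least $\lambda^{j-D-1}(g_e(Q)-\tau/2)$.

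Given $s$ and $u$, consider the zero-sum game in which the maximizer picks a challenge or $\varnothing$, the minimizer picks $Q\in\mathcal Q$, and

$$G(e,Q)=\frac{g_e(Q)-\tau/2}{\lambda}-r(x(s),u;Q),\qquad G(\varnothing,Q)=-r(x(s),u;Q).\tag{2}$$

If $s$ survives $Q$, then $G(\varnothing,Q)\ge-\varepsilon$. Otherwise some challenge has $G(e,Q)\ge1$. By the minimax theorem, the value is at least $-\varepsilon$.

The learner takes a mixed strategy $p$ that guarantees $-2\varepsilon$ and draws from it. If it draws $e=(j,a')$, it accepts $e$ with probability $\lambda^{D-j}$. In all other cases it keeps its state. The expected decrease of $\Psi(Q)$ is at least

$$\sum_{e\ne\varnothing}p_e\,\frac{g_e(Q)-\tau/2}{\lambda}\ \ge\ r(x(s),u;Q)-2\varepsilon .\qquad ∎$$

The learner never stores or estimates a matrix $Q$. It holds a transcript, and makes random edits that improve it on average for every deviation that has just profited by more than $2\varepsilon$.

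## 4. Analysis of Swap Regret in Nearly Linear Memory

**Theorem 4.1.** *Let $n\ge2$, $0<\varepsilon\le\frac12$ and $m=\log^3(n/\varepsilon)\log^5 n$. There are a learner with $O(nm)$ bits of memory and a number $T_0=2^{O(m)}$ with the following property. From every initial state, against every environment, and for all $\delta\in(0,\frac12]$ and $T\ge T_0\log(1/\delta)$, both the swap regret and the strong swap regret are at most $\varepsilon T$ with probability at least $1-\delta$.*

*One round can be computed in time $\mathrm{poly}(n/\varepsilon)$, using $n\cdot\mathrm{polylog}(n/\varepsilon)$ bits of working space.*

By Proposition 3.5, we need a sound protocol with polylogarithmically many answers, each of nearly linear size. The protocol follows the stationary distribution of $Q$ with restarts, and halves the restart rate in each of a sequence of stages. A stage has three steps. Step I elicits a coarse description of the chain. Step II uses this description to solve linear systems with few matrix–vector products. Step III uses the solver to halve the restart rate.

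### 4.1 Balanced Vectors and Measurements

Let $N$ be the least power of two that is at least $C_0n/\varepsilon$. Here $C_0$ is an absolute constant, large enough for the numerical inequalities below. Set

$$H=\log N,\quad \eta=N^{-6},\quad \Lambda=N^4,\quad \tau=N^{-21},\quad \beta=\frac1{8\lceil\log n\rceil},\quad \mu=\frac{\beta^2}{16},\quad \theta=\frac\mu9 .$$

In particular, we may assume $72\mu^{-2}\le\sqrt N$.

The protocol performs *checks* on quantities computed from earlier answers. If a check fails, the protocol halts and sets $x(s)=v$. The remaining questions then have cost zero and no challenges, while the challenges already generated stay on the list. The checks keep all costs in $[0,1]$ for arbitrary transcripts.

In Lemmas 4.2–4.5 we fix $Q$ and a transcript that survives $Q$. We assume that no check has failed before the step under discussion.

To *measure* an affine map $f:\mathcal Q\to[-\Lambda,\Lambda]^n$ is to ask for $a\in(\eta\mathbb Z\cap[-\Lambda,\Lambda])^n$ at cost

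$$\frac{\|a\|_2^2-2\langle a,f(Q)\rangle+n\Lambda^2}{4n\Lambda^2}\in[0,1].$$

The challenges change one coordinate of $a$ by $\pm\eta$, staying within the answer set.

**Lemma 4.2.** *The answer to every measurement satisfies $\|a-f(Q)\|_\infty\le\eta$.*

*Proof.* Otherwise, moving an offending coordinate by $\eta$ towards $f(Q)$ gains more than $\eta^2/(4n\Lambda^2)\ge\tau$. ∎

For $\alpha>0$, let $M_\alpha=(1+\alpha)I-Q^\top$. Its inverse $\sum_{k\ge0}(1+\alpha)^{-k-1}(Q^\top)^k$ is nonnegative and has $\ell_1$ operator norm $1/\alpha$. Call $x$ *$\alpha$-balanced* if

$$\|M_\alpha x-\alpha v\|_1\le\frac{\alpha}{2n}.$$

In that case every entry of $M_\alpha x$ lies in $[\frac\alpha{2n},\frac{3\alpha}{2n}]$, so $x\ge0$. Since $\mathbf 1^\top M_\alpha=\alpha\mathbf 1^\top$, we also have $\frac34\le\|x\|_1\le\frac54$.

A stage receives a number $\alpha\in[\varepsilon/2,8n]$ and a vector $x$. It first checks that $x\ge0$ and $\|x\|_1\le2$. Write $X=\operatorname{diag}(x)$ and $F=XQ$. Give each unordered pair of distinct actions the weight $w_{ij}=F_{ij}+F_{ji}$, so that the total weight is at most $2$. Comparing entries shows that

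$$B:=M_\alpha X=\Gamma+L+A,\tag{3}$$

where

$$\Gamma=\tfrac12\operatorname{diag}(\alpha x+M_\alpha x),\qquad y^\top Lz=\tfrac12\sum_{\{i,j\}}w_{ij}(y_i-y_j)(z_i-z_j),\qquad A=\tfrac12(F-F^\top).$$

For a set $E$ of pairs, $w(E)$ denotes its weight. The matrices $L_E$ and $A_E$ retain only the contributions of pairs in $E$.

### 4.2 Step I: Eliciting a Preconditioner

Let $E_1$ consist of all pairs. For $h=1,\dots,H$, the protocol asks three questions.

1. It measures the degrees $\big(\sum_{j:\{i,j\}\in E_h}w_{ij}\big)_i$ and adds $2\eta$ to each coordinate of the answer, obtaining $d^h$. It checks that $\min_i d^h_i\ge\eta$ and $\|d^h\|_1\le5$.

2. It asks for a partition $\mathcal P_h$ of the actions. A partition $\mathcal P$, in which $i$ belongs to the part $\mathcal P(i)$, costs
$$\frac13\Big[w(\text{pairs of }E_h\text{ separated by }\mathcal P)+\beta\sum_i d_i^h\big\lfloor\log|\mathcal P(i)|\big\rfloor\Big]\in[0,1].$$
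Let $E_{h+1}$ be the set of pairs of $E_h$ separated by $\mathcal P_h$. For $C\in\mathcal P_h$, let $E_{h,C}$ be the set of pairs of $E_h$ inside $C$.

3. It measures $\sum_{C\in\mathcal P_h}A_{E_{h,C}}\mathbf 1$, calls the answer $q^h$, and checks that $\|q^h\|_\infty\le2$.

One challenge to $\mathcal P_h$ is the partition with a single part. The others come from *test vectors*, which are declared in Step II of the same stage. For a test vector $z$ and a part $C$, consider each set

$$Y=\{i\in C:z_i>t\}\quad\text{or}\quad Y=\{i\in C:z_i<t\},\qquad t\in\mathbb R,\quad 0<|Y|\le|C|/2 .$$

Splitting $C$ into $Y$ and $C\setminus Y$ is a challenge. Each test vector gives at most $n$ challenges to $\mathcal P_h$.

Let $\pi_{h,C}$ be the restriction of $d^h$ to $C$, normalized to sum to one, and let $q_{h,C}$ be the restriction of $q^h$ to $C$. Both are extended by zeros. Put

$$\operatorname{Var}_{h,C}(z)=\sum_{i\in C}d_i^h\big(z_i-\langle\pi_{h,C},z\rangle\big)^2 .$$

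Define a symmetric matrix $U$ and an antisymmetric matrix $K$ by

$$\|z\|_U^2=z^\top Uz=\frac\alpha2\sum_i\Big(x_i+\frac1n\Big)z_i^2+\sum_{h,C}\operatorname{Var}_{h,C}(z),\qquad K=\sum_{h,C}\big(q_{h,C}\pi_{h,C}^\top-\pi_{h,C}q_{h,C}^\top\big).$$

Both are determined by the transcript. The checks alone imply

$$U\succeq I/N,\qquad \|U\|_2\le10n+5H\le N,\qquad \|K\|_2\le4H\sqrt n\le N.\tag{4}$$

The next lemma says that, once the known matrix $K$ is subtracted, $B$ is well conditioned relative to $U$ in the directions that will be used.

**Lemma 4.3.** *Suppose $x$ is $\alpha$-balanced. Then no check in Step I fails, and $\widehat B=B-K$ satisfies:*

*(i) $|y^\top\widehat Bz|\le3\|y\|_U\|z\|_U$ for all $y$ and $z$;*

*(ii) $z^\top\widehat Bz\ge\mu\|z\|_U^2$ for every test vector $z$ of this stage.*

*Proof.* By Lemma 4.2, $d_i^h$ exceeds the true degree by an amount in $[\eta,3\eta]$. Hence $\|d^h\|_1\le2w(E_h)+3n\eta\le5$. The entries measured in the third question have absolute value at most one. All checks therefore pass.

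The single-part challenge gives

$$w(E_{h+1})\le\tfrac18\|d^h\|_1+3\tau\le\tfrac14w(E_h)+\tfrac12n\eta ,$$

and so $w(E_{H+1})\le3N^{-2}$. The sets $E_{h,C}$ and $E_{H+1}$ partition the pairs. Since $x$ is balanced, we also have

$$\tfrac12\cdot\tfrac\alpha2\operatorname{diag}(x+v)\preceq\Gamma\preceq\tfrac32\cdot\tfrac\alpha2\operatorname{diag}(x+v).\tag{5}$$

*(i)* Fix $h$ and $C$, write $E=E_{h,C}$, and drop the subscripts on $\pi$ and $\operatorname{Var}$. Let $z^\circ=z-\langle\pi,z\rangle\mathbf 1$, and define $y^\circ$ likewise. Since $d^h$ dominates the degrees,

$$z^\top L_Ez\le\sum_{\{i,j\}\in E}w_{ij}\big((z_i^\circ)^2+(z_j^\circ)^2\big)\le\operatorname{Var}(z).$$

As $L_E$ is positive semidefinite, $|y^\top L_Ez|\le\sqrt{\operatorname{Var}(y)\operatorname{Var}(z)}$.

Let $\bar q=A_E\mathbf 1$. Antisymmetry gives

$$y^\top A_Ez=(y^\circ)^\top A_Ez^\circ+y^\top(\bar q\pi^\top-\pi\bar q^\top)z .$$

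Because $|A_{ij}|\le w_{ij}/2$, the Cauchy–Schwarz inequality bounds the first term in absolute value by $\frac12\sqrt{\operatorname{Var}(y)\operatorname{Var}(z)}$. The second term is the contribution of $(h,C)$ to $y^\top Kz$, except that $\bar q$ replaces its measured value.

Summed over $h$ and $C$, these measurement errors amount to at most $2Hn\eta\|y\|_\infty\|z\|_\infty$. The pairs in $E_{H+1}$ contribute at most $3w(E_{H+1})\|y\|_\infty\|z\|_\infty$ to $|y^\top(L+A)z|$. By (4), the two together are at most

$$N^{-1}\|y\|_2\|z\|_2\le\|y\|_U\|z\|_U .$$

By (5) and Cauchy–Schwarz, the other terms of (3) minus $K$ contribute at most $\frac32\|y\|_U\|z\|_U$. This proves (i).

*(ii)* The antisymmetric terms vanish, so $z^\top\widehat Bz=z^\top\Gamma z+z^\top Lz$. In view of (5), it suffices to show that $z^\top L_Ez\ge\mu\operatorname{Var}(z)$ for each $E=E_{h,C}$.

Consider a challenge set $Y$. Splitting it off lowers $\lfloor\log|\mathcal P_h(i)|\rfloor$ by at least one for $i\in Y$, and raises it for no $i$. Let $\partial Y$ be the set of pairs of $E$ with exactly one end in $Y$. Survival and $d^h(Y)\ge\eta$ give

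$$w(\partial Y)\ge\beta\,d^h(Y)-3\tau\ge\tfrac\beta2\,d^h(Y).$$

We finish with the usual proof of Cheeger's inequality. Let $t_0$ be a median of the values $(z_i)_{i\in C}$, and let $y$ be the positive or the negative part of $z-t_0$ on $C$. For $t\ge0$, each nonempty set $\{i:y_i^2>t\}$ is a challenge set. Integrating over $t$ and applying Cauchy–Schwarz,

$$\frac\beta2\sum_{i\in C}d_i^hy_i^2\le\sum_Ew_{ij}|y_i^2-y_j^2|\le\Big(\sum_Ew_{ij}(y_i-y_j)^2\Big)^{1/2}\Big(2\sum_{i\in C}d_i^hy_i^2\Big)^{1/2}.$$

Thus $\sum_Ew_{ij}(y_i-y_j)^2\ge\frac{\beta^2}8\sum_Cd_i^hy_i^2$. Adding this inequality for the two parts gives

$$2z^\top L_Ez=\sum_Ew_{ij}(z_i-z_j)^2\ge\frac{\beta^2}8\sum_{i\in C}d_i^h(z_i-t_0)^2\ge2\mu\operatorname{Var}(z).\qquad ∎$$

### 4.3 Step II: Solving a Linear System

Let $P=U+\theta K$ and $k_*=108\mu^{-2}H$. The procedure $\mathrm{Solve}(b)$ checks that $\|b\|_1\le2\alpha$ and sets $z_0=0$. For $k=0,\dots,k_*$, it does the following.

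1. It measures $Q^\top Xz_k$. Subtracting the answer from $(1+\alpha)Xz_k$ gives an estimate $\tilde b_k$ of $Bz_k$.

2. It computes, by a fixed deterministic routine, a vector $\sigma_k$ with $\|P\sigma_k-\theta(b-\tilde b_k)\|_2\le N^{-5}$. It declares $\sigma_k$ a test vector.

3. It sets $z_{k+1}=z_k+\sigma_k$ and checks that $\|z_{k+1}\|_2\le N^3$.

The output is $Xz_{k_*}$. The check in item 3 keeps the measured map within $[-\Lambda,\Lambda]^n$. Item 2 does not involve $Q$, and Section 4.5 describes the routine.

**Lemma 4.4.** *Suppose $x$ is $\alpha$-balanced and $\|b\|_1\le2\alpha$. Then no check in $\mathrm{Solve}(b)$ fails, and its output $y$ satisfies $\|M_\alpha y-b\|_1\le\alpha/(16n)$.*

*Proof.* By Lemma 4.2,

$$P\sigma_k=\theta(b-Bz_k)+\zeta_k,\qquad\|\zeta_k\|_2\le2N^{-5}.\tag{6}$$

Subtracting consecutive equations gives

$$P\sigma_{k+1}=(U-\theta\widehat B)\sigma_k+\zeta_{k+1}-\zeta_k .$$

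Let $\|y\|_*=(y^\top U^{-1}y)^{1/2}$, which is at most $\sqrt N\|y\|_2$ by (4). Since $K$ is antisymmetric, $\sigma^\top P\sigma=\|\sigma\|_U^2$. Hence $\|\sigma\|_U\le\|P\sigma\|_*$ for every $\sigma$. Lemma 4.3, applied to the test vector $\sigma_k$, gives

$$\|(U-\theta\widehat B)\sigma_k\|_*^2=\|\sigma_k\|_U^2-2\theta\,\sigma_k^\top\widehat B\sigma_k+\theta^2\|\widehat B\sigma_k\|_*^2\le\Big(1-\frac{\mu^2}9\Big)\|\sigma_k\|_U^2 .$$

With $\rho=1-\mu^2/18$, we obtain $\|\sigma_{k+1}\|_U\le\rho\|\sigma_k\|_U+4N^{-9/2}$. Also $\|\sigma_0\|_U\le N^2$. Therefore, for every $\sigma_k$ computed before a halt,

$$\|\sigma_k\|_U\le\rho^kN^2+72\mu^{-2}N^{-9/2}\le\rho^kN^2+N^{-4}.$$

It follows that

$$\|z_{k+1}\|_2\le\sqrt N\big(18\mu^{-2}N^2+(k_*+1)N^{-4}\big)\le N^3 ,$$

so the procedure never halts.

Finally, $\rho^{k_*}\le N^{-6}$, and so $\|\sigma_{k_*}\|_U\le2N^{-4}$. By (4) and (6), $\theta\|b-Bz_{k_*}\|_2\le5N^{-5/2}$. As $M_\alpha y=Bz_{k_*}$, we conclude that

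$$\|M_\alpha y-b\|_1\le5\sqrt n\,\theta^{-1}N^{-5/2}\le N^{-1}\le\frac{\alpha}{16n}.\qquad ∎$$

### 4.4 Step III: Halving the Restart Rate

Let $J=\lceil\log(16n)\rceil$. The stage ends by computing

$$y_0=0,\qquad y_{j+1}=\mathrm{Solve}\big(\tfrac\alpha2(v+y_j)\big)\quad(0\le j<J).$$

It passes $\alpha/2$ and $y_J$ to the next stage.

**Lemma 4.5.** *If $x$ is $\alpha$-balanced, then no check in the stage fails, and $y_J$ is $(\alpha/2)$-balanced.*

*Proof.* Put $\xi=1/(16n)$. As long as $\|y_j\|_1\le2$, Lemma 4.4 applies and gives

$$\big\|M_\alpha y_{j+1}-\tfrac\alpha2(v+y_j)\big\|_1\le\xi\alpha .$$

Since $M_\alpha^{-1}$ has norm $1/\alpha$, we get $\|y_{j+1}\|_1\le\frac12(1+\|y_j\|_1)+\xi\le2$. The lemma thus applies to every call.

In the same way, $\|y_1-y_0\|_1\le1$ and

$$\|y_{j+1}-y_j\|_1\le\tfrac12\|y_j-y_{j-1}\|_1+2\xi .$$

Hence $\|y_J-y_{J-1}\|_1\le2^{1-J}+4\xi\le6\xi$. Using $M_{\alpha/2}=M_\alpha-\frac\alpha2I$,

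$$\big\|M_{\alpha/2}y_J-\tfrac\alpha2v\big\|_1\le\xi\alpha+\tfrac\alpha2\cdot6\xi=\frac{\alpha/2}{2n}.\qquad ∎$$

The full protocol starts from $x=v$, with $\alpha$ the power of two in $[4n,8n)$. It runs stages while $\alpha>\varepsilon/2$. At the end it checks that $x\ge0$ and $\frac12\le\|x\|_1\le2$, and sets $x(s)=x/\|x\|_1$.

**Proposition 4.6.** *The protocol is $\varepsilon$-sound. It has depth $D=O(H^2\log^5n)$, each answer takes $O(nH)$ bits, and each transcript has $O(nHD)$ challenges.*

*Proof.* Suppose the transcript survives $Q$. The initial vector is balanced, because $\|v-Q^\top v\|_1\le2\le\alpha/(2n)$. By Lemma 4.5 and induction, no check fails, and the final $x$ is $\alpha$-balanced for some $\alpha\le\varepsilon/2$. Then

$$\|x-Q^\top x\|_1\le\|M_\alpha x-\alpha v\|_1+\alpha\|v-x\|_1\le\tfrac52\alpha .$$

Since $\|x\|_1\ge\frac34$, we get $\operatorname{gap}(x(s),Q)\le\frac53\alpha\le\varepsilon$.

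There are $O(H)$ stages, each with $3H+J(k_*+1)=O(H\log^5n)$ questions. Every answer is a grid vector or a partition. A measurement has at most $2n$ challenges. Each of the at most $D$ test vectors gives at most $nH$ challenges, and each partition has one more. ∎

### 4.5 Completing the Proof

*Proof of Theorem 4.1.* Apply Propositions 4.6 and 3.5 with accuracy $\varepsilon/4$. The resulting learner has $O(nHD)=O(nm)$ bits of memory. It satisfies (1) with $\varepsilon/2$ and $W=2^{O(HD)}=2^{O(m)}$.

By Lemma 3.1, with probability at least $1-\delta/2$ its swap regret is at most

$$\tfrac12\varepsilon T+W+W\sqrt{2T\ln(2n^n/\delta)} .$$

For a fixed swap map, the realized gain and $r(x^t,u^t;Q)$ differ by martingale increments bounded by $2$. With probability at least $1-\delta/2$, the strong swap regret therefore exceeds the swap regret by at most $2\sqrt{2T\ln(2n^n/\delta)}$. Both bounds follow with $T_0=O(W^2n\log n/\varepsilon^2)=2^{O(m)}$.

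It remains to implement a round. The learner first replays the protocol from its transcript, storing all $O(D)$ vectors and partitions that arise.

To solve a system $P\sigma=b'$ in Step II, it iterates $\sigma\leftarrow\sigma+(b'-P\sigma)/(4N^3)$. By (4),

$$\|I-P/(4N^3)\|_2^2\le1-\frac1{4N^4}.$$

The checks bound $\|b'\|_2$ by a polynomial in $N$. So $\mathrm{poly}(N)$ iterations in fixed-point arithmetic with $O(H)$ bits give the required accuracy. Products with $P$ are computed one part $C$ at a time, without forming the matrix. The entries of $x$ grow by $O(H)$ bits per stage, so every stored number has $\mathrm{polylog}(N)$ bits.

The learner then solves the game (2). This game has $O(nHD)$ rows, each named by $O(H)$ bits. Its payoffs are bounded by a polynomial in $N$ and are affine in $Q$. The coefficient of each $Q_{ij}$ can be recomputed from the stored data whenever it is needed. A best response to a distribution on rows therefore picks, for each $i$, the $j$ with the least averaged coefficient, and takes $O(n\log n)$ bits to store.

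Run multiplicative weights on the rows against best responses. For $R$ rows and payoffs bounded by $M$, the average strategy is within $\varepsilon'$ of optimal after $O(M^2\log R/\varepsilon'^2)$ iterations (Freund and Schapire, 1999). Here this takes $\mathrm{poly}(N)$ iterations and stores $O(1)$ numbers per row. Rounding the weights and $u$ to $O(H)$ bits, with a suitable constant, keeps the total error within the slack allowed in Proposition 3.5. The rounded distribution and the acceptance probability $\lambda^{D-j}$ are dyadic, so they can be sampled exactly with fair coins. ∎

**Remark 4.7.** To make the average regret vanish, restart with $\varepsilon=2^{-k}$ in the $k$-th epoch. Give that epoch length $2^{Cm_k}$, where $m_k$ is the corresponding value of $m$ and $C$ is a large constant. Since $m_{k+1}=O(m_k)$, each epoch is much longer than both the earlier epochs and the threshold $T_0$ of the next one. Theorem 4.1 and the Borel–Cantelli lemma then give strong swap regret $o(T)$ almost surely. At large times $T$ the state has $O(n\log T)$ bits, as many as $n$ cumulative payoffs.

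## 5. Linking Memory to External Regret and Equilibria

### 5.1 Swap Regret versus External Regret

A covering argument shows that Theorem 4.1 is nearly optimal. Related counting bounds for adversaries that see the current mixed strategy appear in Peng and Zhang (2023) and Peng and Rubinstein (2023).

**Proposition 5.1.** *A learner with long-run external regret at most $\varepsilon$ has at least $(n-1)\log\frac1{4\varepsilon}$ bits of memory.*

*Proof.* Fix $p\in\Delta$, and let $u^t$ be the indicator of $\{i:p_i>x_i^t\}$. The regret against $p$ in each round is $\frac12\|p-x^t\|_1$. Hence some state satisfies $\frac12\|p-x(s)\|_1\le\varepsilon$, which means that $p\in x(s)+\varepsilon(\Delta-\Delta)$.

These $|\mathcal S|$ sets therefore cover $\Delta$. A convex body $Z$ in dimension $d$ satisfies $\operatorname{vol}(Z-Z)\le\binom{2d}{d}\operatorname{vol}(Z)\le4^d\operatorname{vol}(Z)$ (Rogers and Shephard, 1957). Taking $d=n-1$ gives $|\mathcal S|(4\varepsilon)^{n-1}\ge1$. ∎

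For $\varepsilon\le1/8$, the least memory needed for external regret and for swap regret is thus the same in our model, namely $n$, up to factors polylogarithmic in $n/\varepsilon$.

### 5.2 Learning in Games

**Corollary 5.2.** *Consider any game with $k$ players, at most $n$ actions per player, and payoffs in $[0,1]$. There are uncoupled learning rules with $O(nm)$ bits of memory per player such that, for $T\ge2^{O(m)}\log(k/\delta)$, the empirical distribution of play is an $\varepsilon$-correlated equilibrium with probability at least $1-\delta$. This remains true if each player observes only its own realized payoff.*

*Proof.* With full feedback, let each player run the learner of Theorem 4.1 on its payoffs against the others' realized actions. Take a union bound over the players.

With bandit feedback, let $c=\varepsilon/(4n)$ and run the learner with accuracy $c\varepsilon/4$. This changes $m$ by a constant factor. The player draws its action $i$ from $\tilde x^t=(1-\varepsilon/4)x^t+(\varepsilon/4)v$ and gives the learner the vector

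$$\hat u^t=c\,\frac{u_i^t}{\tilde x_i^t}\,e_i\in[0,1]^n .$$

Regarding this draw as part of the environment, Theorem 4.1 bounds the swap regret of $(x^t)$ on $(\hat u^t)$ by $c\varepsilon T/4$. The conditional mean of $\hat u^t$ is $cu^t$. Up to a martingale error, the swap regret of $(x^t)$ on $(u^t)$ is therefore at most $\varepsilon T/4$.

Replacing $x^t$ by $\tilde x^t$ adds at most $\varepsilon T/2$, and passing to realized actions adds a second martingale error. With the required probability, both errors are $O\big(c^{-1}\sqrt{T\ln(kn^n/\delta)}\big)$. Together they are at most $\varepsilon T/4$ for the stated $T$. ∎

## 6. Discussion

Memory in online learning has been studied from several directions. Lehrer and Solan (2009) show that finite automata can have arbitrarily small regret. Mannor et al. (2007) obtain calibrated forecasts with little memory by restricting the environment. Srinivas et al. (2022), Peng and Zhang (2023) and Peng and Rubinstein (2023) study space bounds for external regret, and obtain sublinear memory against adversaries that cannot see the learner's state. Greenwald et al. (2008) reduce the running time of the classical algorithms for internal regret. In a complementary direction, Soleymani et al. (2026) describe the deviations that mirror descent controls without modification, in terms of exact differential forms.

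Several ingredients of our proof have clear precedents.

- The link between regret and fixed points is due to Blum and Mansour (2007), Hazan and Kale (2007) and Gordon et al. (2008). Theorem 3.3 refines it by showing that memory measures the cost of *eliciting* a fixed point, in the sense of Lambert et al. (2008). Its proof is in the spirit of Blackwell (1956) and of the potential-based view of sufficient statistics in Foster et al. (2018).
- Scoring successive answers with geometrically decreasing weights is a device of rational proofs (Azar and Micali, 2012). The resulting separation of time scales resembles that of Dagan et al. (2024) and Peng and Rubinstein (2024).
- The solver follows the work on directed Laplacians begun by Cohen et al. (2016). Step III adapts the halving scheme of Ahmadinejad et al. (2019). Layered expander decompositions come from Spielman and Teng (2011). Combining a crude approximation of the directed part with an enlarged symmetric part is the partial symmetrization of Kyng et al. (2022).

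Our contribution is to turn such a solver into a short, locally checkable report under costs that are affine in the chain, and to show that any such report drives an online learner.

We have shown that the strongest Φ-regret guarantee in finite games is available with essentially the memory of RD. The learner is not a practical substitute for RD, however. Its constants are very large, it randomizes its state, and it needs quasi-polynomially many rounds. We do not know whether nearly linear memory is compatible with polynomially many rounds, or with deterministic transitions. It is also open whether regret against all linear deviations on a general convex body in $\mathbb R^d$ requires quadratic memory. Our construction does not extend directly to that setting, because it relies on the nonnegativity of $Q$.
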